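\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}

\title{A short proof of a linear bound for Szpiro's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pasten recently bounded the Faltings height of an elliptic curve over $\Q$ in terms of its conductor $N$, and deduced $\log\Delta\ll N\log\log N$ for the minimal discriminant $\Delta$. His argument relies on Shimura curves and on effective equidistribution of Hecke eigenvalues. We give a short proof of his main theorem that needs neither, working instead with a quotient of $X_0(N)$ by Atkin--Lehner involutions. The same proof gives $\log\Delta\ll N$ for every elliptic curve over $\Q$.
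\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X\ll Y$ and $X=O(Y)$ mean that $|X|\le cY$ for an effective constant $c$, which is absolute unless a subscript shows otherwise. We write $\phi$ for Euler's function, $\omega(n)$ for the number of distinct primes dividing $n$, and $\psi(n)=n\prod_{p|n}(1+1/p)$ for the index of $\Gamma_0(n)$ in $\mathrm{SL}_2(\Z)$.

Let $E$ be an elliptic curve over $\Q$, with conductor $N$, minimal discriminant of absolute value $\Delta$, and Faltings height $h(E)$ over $\Q$. The height is bounded below by an effective absolute constant, and $\log\Delta\ll\max\{1,h(E)\}$; see \cite{Silverman}. Thus Szpiro's conjecture $\log\Delta\ll\log N$ would follow from Frey's height conjecture $h(E)\ll\log N$ \cite{Frey}.

The known bounds are much weaker. One has $h(E)\ll_\epsilon N^{1/3+\epsilon}$ for Frey curves \cite{StewartYu}, and $h(E)\ll_\epsilon N^{1/2+\epsilon}$ for curves with integral $j$-invariant \cite{PastenTM}. For arbitrary $E$, Murty and Pasten \cite{MurtyPasten} proved $h(E)\ll N\log N$. This was improved by Pasten \cite{Pasten}, whose main theorem states that
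\begin{equation}\label{EqnPasten}
h(E)\ll M\phi(D)\log\ell
\end{equation}
for every prime $\ell\nmid N$ and every \emph{admissible} factorization $N=DM$, meaning that $D$ is coprime to $M$ and is a product of an even number of distinct primes. He deduced $h(E)\ll N\log\log N$ in general, and $h(E)\ll_S N$ for curves semistable outside a finite set of primes $S$.

We give a simpler proof of \eqref{EqnPasten}, in the following stronger form.

\begin{theorem}[Main result]\label{ThmMain}
Let $E$ be an elliptic curve over $\Q$ of conductor $N$. For every prime $\ell\nmid N$,
$$
h(E)\ll \frac{\psi(N)}{2^{\omega(N)}}\log\ell .
$$
In particular, \eqref{EqnPasten} holds for every admissible factorization $N=DM$. The implicit constants are absolute and effective.
\end{theorem}

Taking $\ell$ as small as possible improves both of Pasten's consequences.

\begin{corollary}\label{Coro}
Every elliptic curve $E$ over $\Q$ satisfies $h(E)\ll\phi(N)$, and hence $\log\Delta\ll N$, with absolute and effective implicit constants.
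\end{corollary}

We keep two ideas of Pasten. One is to bound the modular degree by removing the other systems of Hecke eigenvalues one at a time \cite{PastenShimura}. The other is to use $T_\ell$ for this whenever possible, and to show that the remaining systems are few \cite{Pasten}. The simplification lies in replacing the two deep inputs of \cite{Pasten}.

First, the saving $\phi(D)/D$ in \eqref{EqnPasten} comes there from Shimura curves, through the Jacquet--Langlands correspondence and the refined Ribet--Takahashi formula of \cite{PastenShimura}. We obtain it, and more, from the Riemann--Hurwitz formula for the quotient of $X_0(N)$ by the Atkin--Lehner involutions that fix the newform of $E$. These involutions are a familiar tool for studying the parity of the modular degree; see for instance \cite{Yazdani}.

Second, the multiplicity of an eigenvalue of $T_\ell$ is bounded there by an equidistribution theorem of Murty and Sinha, which rests on the Eichler--Selberg trace formula. (A version for Atkin--Lehner eigenspaces is in \cite{KMRX}.) We use instead that a curve over a finite field has a non-negative number of points. This is the explicit formula method of Serre and of Drinfeld and Vl\u{a}du\c{t} \cite{DV}. Elkies, Howe and Ritzenthaler \cite[Section 2]{EHR} apply it in much the same way to multiplicities of Frobenius angles, in an argument based on an inequality of Smyth that they credit to Rudnick and Konyagin.

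No result of \cite{Pasten} or \cite{PastenShimura} is used below.

\section{Proof of the main result}

Since $h(E)$ is bounded below, we only need an upper bound. Put
$$
B=\frac{\psi(N)}{2^{\omega(N)}}=\prod_{p^e\| N}p^{e-1}\cdot\frac{p+1}{2}.
$$
We have $\sqrt p\le (p+1)/2$ for all $p$, and $(p+1)/2\le p-1$ for $p\ge3$. Hence
\begin{equation}\label{EqnB}
\sqrt N\le B\le \tfrac32\,\phi(N).
\end{equation}
For an admissible factorization $\phi(N)=\phi(M)\phi(D)\le M\phi(D)$, so it suffices to prove $h(E)\ll B\log\ell$.

Let $X=X_0(N)$ and let $J$ be its Jacobian. We identify $\mathcal S=S_2(\Gamma_0(N))$ with the space of holomorphic differentials on $X$, or on $J$, and give it the Petersson inner product. By modularity \cite{Wiles,TaylorWiles,BCDT}, $E$ corresponds to a normalized newform $f\in\mathcal S$ with integer coefficients. Let $u:X\to A$ be the optimal parametrization attached to $f$, and let $\delta$ be its degree. Thus $A$ is $\Q$-isogenous to $E$, the holomorphic differentials on $A$ pull back to $\C f$, and $u_*:H_1(X,\Z)\to H_1(A,\Z)$ is surjective. We start from the classical inequality (see \cite{Frey,MurtyPasten})
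\begin{equation}\label{EqnFrey}
h(E)\le\tfrac12\log\delta+O(1).
\end{equation}
We recall the reason. A N\'eron differential $\eta$ of $A$ pulls back to $2\pi i c f(z)\,dz$ with $c$ a non-zero integer \cite{Edixhoven}. Integrating over $0\le \mathrm{Re}\,z<1$, $\mathrm{Im}\,z>1$ and using $a_1(f)=1$ gives $\delta\int_{A(\C)}|\eta\wedge\bar\eta|\gg1$, which is \eqref{EqnFrey} for $A$. An isogeny of degree at most $163$ joins $A$ to $E$ \cite{Mazur,Kenku}, so $h(E)\le h(A)+\frac12\log163$.

The first lemma is a simple form of Ribet's theorem that $\delta$ divides the congruence number of $f$; compare \cite{ARS}.

\begin{lemma}\label{LemmaDegree}
Let $t$ be an endomorphism of $J$ that kills $f^\perp\subseteq\mathcal S$ and satisfies $tf=mf$ with $m\in\Z$. Then $\delta$ divides $m$.
\end{lemma}

\begin{proof}
On differentials, the trace along $u$ is adjoint to the pull-back, and $u_*u^*=\delta$. So the endomorphism $u^*u_*$ of $J$ kills $f^\perp$ and multiplies $f$ by $\delta$. Therefore $m\,u^*u_*=\delta t$. Choose $\gamma,\gamma'\in H_1(X,\Z)$ whose images in $H_1(A,\Z)$ have intersection number $1$. By the projection formula,
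$$
m=m\,(u_*\gamma\cdot u_*\gamma')=m\,(u^*u_*\gamma\cdot\gamma')=\delta\,(t\gamma\cdot\gamma'),
$$
and $t\gamma\cdot\gamma'$ is an integer.
\end{proof}

We will construct such a $t$ with $m$ non-zero and small. The Atkin--Lehner involutions form a group of $2^{\omega(N)}$ automorphisms of $X$ defined over $\Q$; they are distinct because they send $\infty$ to distinct cusps. They act unitarily on $\mathcal S$, commute with the Hecke operators $T_n$ for $(n,N)=1$, and send $f$ to $\pm f$ \cite{AtkinLehner}. Let $G$ be the subgroup fixing $f$, which has index at most $2$. Let $C=X/G$ and let $g$ be its genus. The genus of $X$ is at most $1+\psi(N)/12$, so the Riemann--Hurwitz formula gives
\begin{equation}\label{EqnGenus}
g-1\le\frac{\psi(N)}{12\cdot\#G}\le\frac B6 .
\end{equation}

The space $V=\mathcal S^G$ of holomorphic differentials on $C$ has an orthogonal basis $f_1=f,f_2,\dots,f_g$ with $T_nf_j=\lambda_j(n)f_j$ for all $n$ coprime to $N$. The $\lambda_j(n)$ are real algebraic integers, and the Weil bound gives $|\lambda_j(p)|\le2\sqrt p$ for primes $p\nmid N$. A standard argument distinguishes the other systems $\lambda_j$ from $\lambda_1$.

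\begin{lemma}\label{LemmaSeparation}
For each $j\ge2$ there is a prime $p\le N^3$ with $p\nmid N$ and $\lambda_j(p)\ne\lambda_1(p)$.
\end{lemma}

\begin{proof}
By the theory of newforms \cite{AtkinLehner}, $\lambda_j$ is the system of eigenvalues of a normalized newform $f'$ of level dividing $N$, and $\lambda_j\ne\lambda_1$ because the $\lambda_1$-eigenspace of $\mathcal S$ is $\C f$. For $d|N$, the operator $U_d:\sum a_nq^n\mapsto\sum a_{dn}q^n$ preserves $\mathcal S$. Hence, with $\mu$ the M\"obius function,
$$
\sum_{(n,N)=1}\bigl(\lambda_1(n)-\lambda_j(n)\bigr)q^n=\sum_{d|N}\mu(d)\,\bigl(U_d(f-f')\bigr)(dz)
$$
is a non-zero element of $S_2(\Gamma_0(N^2))$. By the valence formula, its order at $\infty$ is at most $\psi(N^2)/6\le N^3$. So $\lambda_j(n)\ne\lambda_1(n)$ for some $n\le N^3$ coprime to $N$. As $T_n$ is a polynomial in the $T_p$ with $p|n$, some prime factor of $n$ is as required.
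\end{proof}

For most $j$ the prime $\ell$ already suffices. Let $r\ge1$ be the number of indices $1\le j\le g$ with $\lambda_j(\ell)=\lambda_1(\ell)$.

\begin{lemma}\label{LemmaMultiplicity}
We have $r\log N\le(4g+28\sqrt N)\log\ell$.
\end{lemma}

\begin{proof}
Write $\lambda_j(\ell)=2\sqrt\ell\cos\theta_j$ with $\theta_j\in[0,\pi]$, and put $s_n=\sum_{j=1}^g\cos n\theta_j$.

By Igusa's theorem, $X$ has a smooth projective model over $\Z_\ell$, and $G$ acts on it. The quotient of a smooth projective curve over $\Z_\ell$ by a finite group is smooth \cite[Proposition 10.3.48]{Liu}, so $C$ has good reduction at $\ell$. On the \'etale cohomology $H^1(C)=H^1(X)^G$, the operator $T_\ell$ has the eigenvalues $\lambda_j(\ell)$, each taken twice, and the Eichler--Shimura relation reads $T_\ell=\Fr+\ell\,\Fr^{-1}$ \cite[Chapter 8]{DS}. By duality, $\Fr$ and $\ell\,\Fr^{-1}$ have the same eigenvalues, which are therefore the numbers $\sqrt\ell\,e^{\pm i\theta_j}$. Thus for $n\ge1$,
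$$
0\le\#C(\F_{\ell^n})=\ell^n+1-2\ell^{n/2}s_n,\qquad\text{and so}\qquad s_n\le\ell^{n/2}.
$$

Let $k=\lfloor\log N/\log\ell\rfloor\ge0$. The Fej\'er kernel
$$
K(x)=\frac1{k+1}\Bigl|\sum_{n=0}^ke^{inx}\Bigr|^2=1+2\sum_{n=1}^k\Bigl(1-\frac n{k+1}\Bigr)\cos nx
$$
is non-negative and has $K(0)=k+1$. Since $\theta_j=\theta_1$ for $r$ indices $j$, and $0\le1+\cos n\theta_1\le2$, we get
$$
\begin{aligned}
r(k+1)&\le\sum_{j=1}^g\bigl(K(\theta_j-\theta_1)+K(\theta_j+\theta_1)+2K(\theta_j)\bigr)\\
&=4g+4\sum_{n=1}^k\Bigl(1-\frac n{k+1}\Bigr)(1+\cos n\theta_1)\,s_n
\le4g+8\sum_{n=1}^k\ell^{n/2}\le 4g+28\,\ell^{k/2}.
\end{aligned}
$$
It remains to note that $\ell^k\le N$ and $k+1>\log N/\log\ell$.
\end{proof}

We can now write down $t$. For $j\ge2$, set $p_j=\ell$ if $\lambda_j(\ell)\ne\lambda_1(\ell)$. For the other $r-1$ indices $j\ge 2$, let $p_j\le N^3$ be the least prime as in Lemma \ref{LemmaSeparation}. Define
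$$
t=\Bigl(\sum_{w\in G}w\Bigr)\cdot\prod_{j=2}^g\bigl(T_{p_j}-\lambda_j(p_j)\bigr),
$$
where the product is $1$ if $g=1$. The space $V$ and the Hecke operators on it are defined over $\Q$, so Galois conjugation permutes the systems $\lambda_j$, counted with multiplicity. It fixes $\lambda_1$, so conjugate systems are assigned the same prime. Hence the product is a polynomial in the $T_p$ with coefficients in $\Z$, and $t$ is an endomorphism of $J$.

The sum over $G$ kills $V^\perp$, the product kills $f_2,\dots,f_g$, and the two commute. So $t$ kills $f^\perp$, while $tf=mf$ for the non-zero integer
$$
m=\#G\cdot\prod_{j=2}^g\bigl(\lambda_1(p_j)-\lambda_j(p_j)\bigr).
$$
Here $\#G\le N$, and the $j$-th factor has absolute value at most $4\sqrt{p_j}$. Lemma \ref{LemmaDegree} now gives
$$
\log\delta\le\log|m|\le\log N+(g-r)\log\bigl(4\sqrt\ell\bigr)+(r-1)\log\bigl(4N^{3/2}\bigr)\ll g\log\ell+r\log N .
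$$
By Lemma \ref{LemmaMultiplicity}, \eqref{EqnGenus} and \eqref{EqnB}, this is $\ll(g+\sqrt N)\log\ell\ll B\log\ell$. In view of \eqref{EqnFrey}, Theorem \ref{ThmMain} is proved. \qed

\section{Proof of the corollary}

Write $\omega=\omega(N)$. One of the first $\omega+1$ primes does not divide $N$, so by Bertrand's postulate we may take $\ell\le2^{\omega+1}$ in Theorem \ref{ThmMain}. Since $(p+1)/(2p-2)\le3/4$ for $p\ge5$, we obtain
$$
h(E)\ll(\omega+1)\,\phi(N)\prod_{p|N}\frac{p+1}{2p-2}\ll(\omega+1)\Bigl(\frac34\Bigr)^{\omega}\phi(N)\ll\phi(N).
$$
Together with $\log\Delta\ll\max\{1,h(E)\}$, this proves Corollary \ref{Coro}. \qed

\end{document}
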